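\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Main}{\mathsf{M}}
\newcommand{\Pert}{\mathsf{K}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\M}{M}
\newcommand{\step}[1]{\vspace{2mm}\noindent\underline{#1}}

\title{Strong convergence of conjugate Haar unitaries\\ and optimality of the Bell state}
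\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $U_1,\dots,U_r$ be independent Haar unitary matrices. The limiting norm of a polynomial is known for the matrices $U_i\otimes\overline{U_i}$, and for the matrices $U_i\otimes 1$, $1\otimes V_i$ with an independent copy $(V_i)$. This paper determines it for every polynomial in $U_i\otimes 1$ and $1\otimes\overline{U_i}$, the model behind the additivity violations in quantum information theory. These matrices converge strongly to the left and right regular representations of the free group, acting on a single copy of $\ell^2$. All outliers, with their multiplicities, come from the ideal generated by the Bell projection. The proof rests on a decomposition into a main part and a finite rank part, in the manner of free probability of type B${}^\prime$. As an application, the minimum output entropy of a random unitary channel tensored with its conjugate converges for every $r\ge2$. For large $r$ the limit is $2\log r-(\log r)/r$, and the Bell state is asymptotically the unique minimizer among all inputs.
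\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Backgrounds}

A family of random matrices converges \textit{strongly} if the operator norm of every polynomial in the family converges to the norm of the same polynomial in a limiting family of operators. Haagerup and Thorbj{\o}rnsen proved strong convergence for independent GUE matrices \cite{HT}. Collins and Male proved it for independent Haar unitary matrices $U_1,\dots,U_r$, whose limit is the regular representation of the free group \cite{CM}.

Two extensions to tensor products are known. In the first, the legs are independent: one considers $U_i\otimes1$ and $1\otimes V_i$, where $(V_i)$ is an independent copy of $(U_i)$. This question goes back to Hayes \cite{Hay}. It was solved by Belinschi and Capitaine in the Gaussian case \cite{BeC} and by Bordenave and Collins in the unitary case \cite{BC2}, see also \cite{CGV,MdlS}. There are no outliers in this model. In the second extension, the legs are conjugate but move together: one considers $U_i\otimes\overline{U_i}$. These matrices fix the Bell vector. After work of Hastings \cite{Has1} and Pisier \cite{Pis} on quantum expanders, Bordenave and Collins proved strong convergence on the orthogonal complement of that vector \cite{BC1}.

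Neither result covers the family
\begin{equation}\label{eq:model}
 U_i\otimes 1,\qquad 1\otimes\overline{U_i}\qquad(1\le i\le r),
\end{equation}
in which the legs are conjugate and move separately. Polynomials in \eqref{eq:model} are the maps $Z\mapsto\sum_a P_a(U)\,Z\,Q_a(U)$ on matrices, so this is the natural matrix model for bi-free Haar unitaries \cite{Voi}. The Bell vector is no longer invariant, and the outliers that it creates cannot be removed by passing to an invariant subspace.

The family \eqref{eq:model} also governs the tensor product of a random quantum channel with its conjugate. Hayden and Winter \cite{HW} and Hastings \cite{Has2} disproved additivity conjectures by feeding the Bell state into such a product. For a single channel, the limit of the whole output set is understood \cite{BCN,CFN3}. For the conjugate pair, the output of the Bell state was computed in \cite{CN,CFN2}, and one then asks whether another input has a smaller output entropy. Collins, Fukuda and Nechita \cite{CFN1} and Fukuda and Nechita \cite{FN} showed that the Bell state is optimal within classes of inputs chosen independently of the channel. A minimizer may depend on the channel, however, and a statement about all inputs is a statement about norms of polynomials in \eqref{eq:model}. To the best of our knowledge, both the strong limit of \eqref{eq:model} and the limiting minimum output entropy of the conjugate pair have remained open.

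In this paper we determine the former, and we deduce the latter for random unitary channels.

\subsection{Overview of main results and structure of the paper}

Let $\F$ be the free group on $r\ge2$ generators and let $g\mapsto U_g$ be the representation of $\F$ defined by $U_1,\dots,U_r\in\mathrm U(N)$. We compare two representations of $G=\F\times\F$:
\[
 \pi_N(g,h)=U_g\otimes\overline{U_h}\ \text{ on }\C^N\otimes\C^N,
 \qquad
 \beta(g,h)\delta_k=\delta_{gkh^{-1}}\ \text{ on }\ell^2(\F).
\]
The main result (Theorem \ref{thm:main}) states that, almost surely,
\[
 \lim_{N\to\infty}\|\pi_N(x)\|=\|\beta(x)\|\qquad\text{for all }x\in\C[G].
\]
For selfadjoint $x$, the outliers of $\pi_N(x)$ converge with multiplicities to the discrete eigenvalues of $\beta(x)$ (Corollary \ref{cor:outliers}).

The guiding idea comes from Fujie and Hasebe's free probability of type B${}^\prime$ \cite{FH}, which builds on \cite{Shl,CHS}. There, a random variable is a pair of a main part and a finite rank part. The second component is measured by the nonnormalized trace, and the product of two finite rank parts is retained:
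\begin{equation}\label{eq:typeB}
 (a,f)(a',f')=(aa',\,af'+fa'+ff').
\end{equation}
In \cite{FH} the finite rank part is added to the model or arises from a compression. No such part is visible in \eqref{eq:model}. In Section \ref{sec:framework} we extract one from the geometry of the Cayley tree, and we show that \eqref{eq:typeB} holds up to an error with a controlled Hilbert--Schmidt norm (Proposition \ref{prop:rule}).

The model \eqref{eq:model} differs from the model with independent legs by the covariance of traces of words. Section \ref{sec:cov} contains the central estimate: on the powers $x^p$, the limiting covariance is at most $\|\beta(x)\|^p$ times a polynomial in $p$ (Theorem \ref{thm:growth}). In Section \ref{sec:strong} we derive the main result from this estimate by the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}.

Section \ref{sec:channels} treats the random unitary channel with $r$ equal weights. The minimum output entropy of the conjugate pair converges, for every $r\ge2$, to the value of a variational problem on $\ell^2(\F)$ (Theorem \ref{thm:limit}). We solve this problem for $r\ge10^{14}$, and the Bell state turns out to be the only asymptotic minimizer (Theorem \ref{thm:bell}). The threshold has not been optimized, and we do not identify the minimizer below it.

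The remainder of this section fixes notation and states the known results that we use.

\subsection{The free group and its tree}

Let $s_1,\dots,s_r$ be free generators of $\F$, let $S=\{s_i^{\pm1}\}$, and let $|g|$ be the word length. The Cayley tree has the vertex set $\F$ and the edges $\{y,ys\}$, $s\in S$. We write $[P,Q]$ for the geodesic from $P$ to $Q$. It spells the reduced word $P^{-1}Q$. The following property is used repeatedly.
\begin{enumerate}[label=\rm(T),leftmargin=1.2cm]
\item\label{T} If an edge separates $\{P,Q\}$ from $\{P',Q'\}$, then no edge separates $\{P,P'\}$ from $\{Q,Q'\}$.
\end{enumerate}
Indeed, $[P,Q]$ and $[P',Q']$ are disjoint in the first situation and share an edge in the second.

For $\gamma=(g,h)\in G$ put $|\gamma|=|g|+|h|$. For $y=\sum_\gamma y(\gamma)\gamma\in\C[G]$, let $\len y$ be the largest $|\gamma|$ with $y(\gamma)\ne0$, and let $\|y\|_1,\|y\|_2$ be the norms of the coefficient sequence. Inner products are linear in the first argument. The regular representation of $G$ on $\ell^2(G)$ is denoted by $\lambda$. We have
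\begin{equation}\label{eq:norms}
 \|y\|_2\le\|\lambda(y)\|\le\|\beta(y)\|,\qquad
 \|yy'\|_2,\ \|y'y\|_2\le\|\lambda(y)\|\,\|y'\|_2 .
\end{equation}
Only $\|\lambda(y)\|\le\|\beta(y)\|$ needs a comment. If $k_n=s_1^ns_2^n$, then $|k_n^{-1}gk_n|\to\infty$ for every $g\ne e$. Hence $\langle\beta(\gamma)\delta_{k_n},\delta_{k_n}\rangle\to\one\{\gamma=(e,e)\}$, and so $\lambda$ is weakly contained in $\beta$.

A unitary representation $\varrho$ of $\F$ is called \textit{tempered} if it is weakly contained in the regular representation. Haagerup's inequality \cite{Haa} says that, for tempered $\varrho$,
\begin{equation}\label{eq:haagerup}
 \|\varrho(c)\|\le(\ell+1)\|c\|_2\quad\text{if $c\in\C[\F]$ is supported on words of length $\ell$.}
\end{equation}
The representations $\beta(g,e)$ and $\beta(e,g)$ are tempered. So is the restriction of $\beta(g,g)$ to $\delta_e^\perp$, because centralizers of nontrivial elements are cyclic.

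\subsection{Haar unitary matrices}

Let $(V_i)$ be an independent copy of $(U_i)$ and put $\pi_N'(g,h)=U_g\otimes\overline{V_h}$. Let $\Omega_N=N^{-1/2}\sum_a e_a\otimes e_a$ be the Bell vector. We denote by $q_N$ and $q$ the projections onto $\C\Omega_N$ and $\C\delta_e$, respectively.

\begin{definition}
Let $g,h\in\F\setminus\{e\}$ have cyclic reductions $u,v$. We define $\cov(g,h)$ to be the number of $j\in\{0,\dots,|v|-1\}$ such that the rotation of $v$ by $j$ letters equals $u$. We put $\cov(g,h)=0$ if $g=e$ or $h=e$, and we extend $\cov$ linearly to $\C[G]$.
\end{definition}

\begin{enumerate}[label=\rm(H\arabic*),leftmargin=1.3cm]
\item\label{H1} \textit{Fluctuations} \cite{MSS,Rad}. For $g\ne e$ one has $\E\Tr U_g\to0$. For all $g,h$,
\[
 \cov_N(g,h):=\E[\Tr U_g\,\overline{\Tr U_h}]-\E[\Tr U_g]\,\E[\overline{\Tr U_h}]\longrightarrow\cov(g,h).
\]
\item\label{H2} \textit{Rationality} \cite{CS}. If $|g|+|h|\le L$, then $\cov_N(g,h)\prod_{|j|\le L}(N+j)^L$ agrees with a polynomial in $N$ for $N\ge L$. Indeed, by the Weingarten formula and the character expansion of the Weingarten function, $\cov_N(g,h)$ is a linear combination of nonnegative powers of $N$ divided by at most $L$ factors $N+j$ with $|j|\le L$.
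\item\label{H3} \textit{Concentration} \cite{MM}. If $f\colon\mathrm U(N)^m\to\mathbb R$ is $1$-Lipschitz for the Hilbert--Schmidt distance, then $\PP(|f-\E f|\ge t)\le2e^{-cNt^2}$ with an absolute constant $c>0$.
\item\label{H4} \textit{Independent legs} \cite{BC2}, see also \cite{CGV,MdlS}. For every $x\in\C[G]$ one has $\|\pi_N'(x)\|\to\|\lambda(x)\|$ in probability.
\item\label{H5} \textit{Spectral gap} \cite{Has1,BC1}. For $x_0=\frac1{2r}\sum_{s\in S}(s,s)$ one has $\|\pi_N(x_0)(1-q_N)\|\to\sqrt{2r-1}/r<1$ in probability.
\end{enumerate}
The norms in \ref{H4} and \ref{H5}, as well as $\|\pi_N(x)\|$, are bounded and Lipschitz uniformly in $N$. By \ref{H3}, convergence in probability of any of them implies exponentially small deviation probabilities, and hence almost sure convergence. Likewise, \ref{H1} and \ref{H3} give, almost surely,
\begin{equation}\label{eq:vacuum}
 \langle\pi_N(g,h)\Omega_N,\Omega_N\rangle=\frac1N\Tr U_{gh^{-1}}\longrightarrow\langle\beta(g,h)\delta_e,\delta_e\rangle .
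\end{equation}

\section{Framework: main part and perturbation part}\label{sec:framework}

\subsection{Polygons in the tree}

A \textit{polygon} is a sequence of vertices $P_1=e,P_2,\dots,P_m$. Its sides are the geodesics $[P_a,P_{a+1}]$, where $P_{m+1}=P_1$, and its \textit{hull} is the union of the sides. Every edge of the hull lies on a positive even number of sides. The \textit{shape} of a polygon is the matrix of distances between its vertices. The shape determines the hull as an abstract tree with $m$ marked vertices.

Suppose that each side is given one of the colours $1,\dots,d$. We call a polygon \textit{doubly covered} if every edge of its hull lies on sides of at least two different colours. This property depends only on the shape. The next lemma combines Haagerup's counting argument with a case of Finner's inequality \cite{Fin}.

\begin{lemma}\label{lem:cover}
For each colour $\alpha$, let $f_\alpha$ be a square summable function of the words spelled by the sides of colour $\alpha$. Then the sum of $\prod_\alpha|f_\alpha|$ over all polygons of a fixed doubly covered shape is at most $\prod_\alpha\|f_\alpha\|_2$.
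\end{lemma}

\begin{proof}
Orient the edges of the abstract hull and attach to each edge a variable with values in $S$. A polygon of the given shape is determined by the values of these variables. Let $\tilde f_\alpha$ be the following function of the variables on the sides of colour $\alpha$: it equals $|f_\alpha|$ if these sides spell reduced words, and it vanishes otherwise. The words determine the variables, so $\|\tilde f_\alpha\|_2\le\|f_\alpha\|_2$.

It suffices to bound the sum of $\prod_\alpha\tilde f_\alpha$ over all values of all variables. Each variable $v$ occurs in at least two of the functions. Apply the Cauchy--Schwarz inequality to two of them, and $\ell^\infty\le\ell^2$ to the others that contain $v$. The sum over $v$ is then at most the product in which every $\tilde f_\alpha$ containing $v$ is replaced by $(\sum_v\tilde f_\alpha^2)^{1/2}$. This replacement preserves the $\ell^2$ norms, and we eliminate the variables one by one.
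\end{proof}

\subsection{The multiplication rule of type B${}^\prime$}

We picture $k\in\F$ as the segment $[e,k]$. The operator $\beta(g,h)$ moves its endpoints to $g^{-1}$ and $kh^{-1}$, and the new segment spells $gkh^{-1}$. The perturbation part records the moves in which both endpoints cross a common edge in the same direction.

\begin{definition}
For $\gamma=(g,h)$ and $k\in\F$, put $o(\gamma,k)=1$ if some edge separates $\{e,k\}$ from $\{g^{-1},kh^{-1}\}$, and $o(\gamma,k)=0$ otherwise. Define
\[
 \Pert(\gamma)\delta_k=o(\gamma,k)\,\delta_{gkh^{-1}},\qquad \Main(\gamma)=\beta(\gamma)-\Pert(\gamma),
\]
and extend linearly to $\C[G]$. We call $\Main(y)$ the \textit{main part} and $\Pert(y)$ the \textit{perturbation part} of $\beta(y)$.
\end{definition}

If $o(\gamma,k)=1$ then $|k|\le|\gamma|$, so $\Pert(y)$ has finite rank. For example, $\Pert(s,s)=q$ for $s\in S$. We say that $y$ has \textit{one leg} if it is supported on $\F\times\{e\}$ or on $\{e\}\times\F$. In this case one endpoint does not move, and $\Pert(y)=0$.

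\begin{lemma}\label{lem:main_part}
If $y$ is supported on pairs $(g,h)$ with $|g|=a$ and $|h|=b$, then
\[
 \|\Main(y)\|\le(2a+1)(2b+1)(2a+2b+1)\|y\|_2 .
\]
\end{lemma}

\begin{proof}
Let $\xi,\eta$ be supported on words of lengths $\ell,\ell'$. Then $\langle\Main(y)\xi,\eta\rangle$ is the sum of $y(g,h)\xi(k)\overline{\eta(gkh^{-1})}$ over the polygons $e,g^{-1},kh^{-1},k$ with $o=0$. Colour the sides according to the three functions $y,\xi,\eta$. An edge lying on sides of one colour only would lie on exactly the two sides of $y$, which forces $o=1$. So these polygons are doubly covered. The two diagonals have at most $(2a+1)(2b+1)$ possible pairs of lengths, and Lemma \ref{lem:cover} gives
\[
 |\langle\Main(y)\xi,\eta\rangle|\le(2a+1)(2b+1)\|y\|_2\|\xi\|\|\eta\|.
\]
The left-hand side vanishes unless $|\ell-\ell'|\le a+b$. Summing over $\ell,\ell'$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:rule}
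Let $y,y'\in\C[G]$ and $\len y+\len y'\le n$. Then
\begin{align*}
 \Main(yy')&=\Main(y)\Main(y')-R,\\
 \Pert(yy')&=\Main(y)\Pert(y')+\Pert(y)\Main(y')+\Pert(y)\Pert(y')+R,
\end{align*}
where $\|R\|_{\HS}\le(n+1)^{15}\|y\|_2\|y'\|_2$.
\end{proposition}

\begin{proof}
Define $R$ by the first identity. The second one follows because $\beta$ is multiplicative. For $\gamma=(g,h)$, $\gamma'=(g',h')$ and $k\in\F$, put
\[
 X_0=e,\quad X_1=g'^{-1},\quad X_2=(gg')^{-1},\qquad Y_0=k,\quad Y_1=kh'^{-1},\quad Y_2=k(hh')^{-1}.
\]
Let $o_{ab}\in\{0,1\}$ indicate that some edge separates $\{X_a,Y_a\}$ from $\{X_b,Y_b\}$. For a finitely supported function $Z$ on $\F\times\F$,
\[
 \sum_{k,k'}Z(k,k')\langle R\delta_k,\delta_{k'}\rangle
 =\sum_{\gamma,\gamma',k}\omega\; y(\gamma)\,y'(\gamma')\,Z(X_0^{-1}Y_0,X_2^{-1}Y_2),
\]
where $\omega=(1-o_{01})(1-o_{12})-(1-o_{02})\in\{-1,0,1\}$. Consider the hexagon $X_0,X_1,X_2,Y_2,Y_1,Y_0$. Each of $y',y,Z$ is a function of two of its sides, and we colour the sides accordingly. Suppose that an edge of the hull lies on sides of one colour only. It then lies on both sides of that colour, and there are three cases.
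\begin{itemize}
\item The colour is $y'$. The edge separates $\{X_0,Y_0\}$ from the other four vertices, so $o_{01}=o_{02}=1$.
\item The colour is $y$. The edge separates $\{X_2,Y_2\}$ from the other four vertices, so $o_{12}=o_{02}=1$.
\item The colour is $Z$. The edge separates $\{X_0,X_1,X_2\}$ from $\{Y_0,Y_1,Y_2\}$, so $o_{01}=o_{12}=o_{02}=0$ by \ref{T}.
\end{itemize}
In each case $\omega=0$. Hence only doubly covered hexagons contribute. Every edge of such a hexagon lies on a side of colour $y$ or $y'$. The hull therefore has at most $n$ edges, and there are at most $(n+1)^{15}$ shapes. By Lemma \ref{lem:cover} the sum is bounded by $(n+1)^{15}\|y\|_2\|y'\|_2\|Z\|_2$, as required.
\end{proof}

If $y$ has one leg, then $\Pert(y)=0$ and $\Main(y)=\beta(y)$. Proposition \ref{prop:rule} then reads
\begin{equation}\label{eq:oneleg}
 \|\Pert(yy')-\beta(y)\Pert(y')\|_{\HS},\quad\|\Pert(y'y)-\Pert(y')\beta(y)\|_{\HS}\ \le\ (n+1)^{15}\|y\|_2\|y'\|_2 .
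\end{equation}

\begin{corollary}\label{cor:powers}
Let $x\in\C[G]$ with $\|\beta(x)\|\le1$. Let $y=\gamma x^t\gamma'$, where $\gamma,\gamma'\in G$, $t\ge0$ and $|\gamma|+t\len x+|\gamma'|\le n$. Then
\[
 \|\Pert(y)\|_{\HS}\le2(t\|x\|_1+2)(n+1)^{15}.
\]
\end{corollary}

\begin{proof}
Write a group element as $(g,e)(e,h)$ and apply \eqref{eq:oneleg} twice. By linearity, for any $z,y'\in\C[G]$ with $\len z+\len y'\le n$,
\[
 \|\Pert(zy')\|_{\HS},\ \|\Pert(y'z)\|_{\HS}\le\|\beta(z)\|\,\|\Pert(y')\|_{\HS}+2(n+1)^{15}\|z\|_1\|y'\|_2 .
\]
Start from $\Pert(e,e)=0$ and multiply successively by the $t+2$ factors of $y$. All partial products have $\ell^2$ norm at most $1$ by \eqref{eq:norms}.
\end{proof}

\section{Fluctuations and the norm of $\beta$}\label{sec:cov}

This section is devoted to the following estimate.

\begin{theorem}\label{thm:growth}
For every $x\in\C[G]$ there is a constant $C$ such that
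\[
 |\cov(x^p)|\le Cp^{21}\|\beta(x)\|^p,\qquad p\ge1.
\]
\end{theorem}

Growth estimates of this kind are usually proved by cutting a walk at a bounded number of times, as in \cite{CGTV,MdlS}. There the comparison is with the regular representation, and one can reduce to positive coefficients. Here the cancellations that determine $\|\beta(x)\|$ have to be preserved. We therefore cut by an exact signed formula. The two legs are cut at different times, which leads to the bilinear form treated first.

\subsection{The crossing form}

For $A,B\in\C[G]$ define
\[
 \Xi(A,B)=\sum_{g_1g_2=h_2h_1}A(g_1,h_1)\,B(g_2,h_2).
\]

\begin{lemma}\label{lem:crossing}
If $\len A+\len B\le n$, then
\[
 |\Xi(A,B)|\le\|\Pert(A)\|_{\HS}\|B\|_2+\|A\|_2\|\Pert(B)\|_{\HS}+(n+1)^6\|A\|_2\|B\|_2 .
\]
\end{lemma}

\begin{proof}
Put $w=g_1g_2=h_2h_1$ and consider the polygon $e,g_1,w,h_2$. The sides $[e,g_1]$ and $[h_2,w]$ spell the arguments of $A$, and the other two sides spell those of $B$. We divide the terms into three classes. The first two are disjoint by \ref{T}.

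In the first class, some edge separates $\{g_1,w\}$ from $\{e,h_2\}$. After translation by $g_1^{-1}$, this means $o((g_1,h_1),g_2)=1$. Since the constraint is $g_1g_2h_1^{-1}=h_2$, the class contributes
\[
 \sum_{g_2,h_2}B(g_2,h_2)\langle\Pert(A)\delta_{g_2},\delta_{h_2}\rangle .
\]
In the second class, some edge separates $\{w,h_2\}$ from $\{g_1,e\}$. After translation by $w^{-1}$, this means $o((g_2,h_2),h_1^{-1})=1$. Since the constraint is also $g_2h_1^{-1}h_2^{-1}=g_1^{-1}$, the class contributes
\[
 \sum_{g_1,h_1}A(g_1,h_1)\langle\Pert(B)\delta_{h_1^{-1}},\delta_{g_1^{-1}}\rangle .
\]
We bound both sums by the Cauchy--Schwarz inequality. The remaining polygons are doubly covered and have at most $(n+1)^6$ shapes, so Lemma \ref{lem:cover} applies.
\end{proof}

\subsection{The covariance along a walk}

A \textit{letter} of $G$ is one of the elements $(e,e)$, $(s,e)$, $(e,s)$ with $s\in S$. Let $a_1,\dots,a_n$ be letters, and write $a_1\cdots a_i=(X_i,Y_i)$ for $0\le i\le n$. For $s,\sigma\in S$ put
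\begin{align*}
 \eps_s(i)&=\one\{a_{i+1}=(s,e)\}-\one\{a_i=(s^{-1},e)\},\\
 \eps_\sigma(i,l)&=\one\{a_{l+1}=(\sigma,e)\}-\one\{l>i,\ a_l=(\sigma^{-1},e)\},\\
 \eps'_s(j)&=\one\{a_{j+1}=(e,s)\}-\one\{a_j=(e,s^{-1})\},\\
 \chi_{s,\sigma}(y)&=\one\{|ys|>|y|,\ |y\sigma|>|y|\},
\end{align*}
with the convention $a_0=a_{n+1}=(e,e)$.

\begin{lemma}\label{lem:walk}
For $(g,h)=a_1\cdots a_n$ we have
\begin{multline}\label{eq:walk}
 \cov(g,h)=-\sum_{s,\sigma\in S}\ \sum_{0\le i\le l\le n}\ \sum_{j=0}^n\eps_s(i)\,\eps_\sigma(i,l)\,\eps_s'(j)\\
 \times\chi_{s,\sigma}(X_i)\,\one\{X_l=gX_i\}\,\one\{X_i^{-1}gX_i=Y_j^{-1}hY_j\}.
\end{multline}
\end{lemma}

\begin{proof}
Let $b_g(y,s)$ be $1$ if $[e,g]$ traverses the oriented edge $(y,ys)$, let it be $-1$ if $[e,g]$ traverses that edge backwards, and $0$ otherwise. In a tree, every walk from $e$ to $g$ has these net crossing numbers. Hence
\begin{equation}\label{eq:net}
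 b_g(y,s)=\sum_{i:\,X_i=y}\eps_s(i),\qquad b_h(z,s)=\sum_{j:\,Y_j=z}\eps'_s(j).
\end{equation}

\step{Step 1: the second leg.} Put $\phi(w,s)=\sum_z b_h(z,s)\one\{z^{-1}hz=w\}$. Write $h=cvc^{-1}$ without cancellation, where $v$ is cyclically reduced. The last part $[cv,h]$ of $[e,h]$ is the translate by $h$ of the first part $[e,c]$, traversed backwards. Since $z$ and $hz$ give the same conjugate of $h$, these two parts cancel in $\phi$. The vertices of the middle part $[c,cv]$ give the rotations of $v$. Thus $\phi(w,s)=0$ unless $w\ne e$ is cyclically reduced, and in that case
\begin{equation}\label{eq:phi}
 \phi(w,s)=\cov(w,h)\bigl(\one\{w\text{ begins with }s\}-\one\{w\text{ ends with }s^{-1}\}\bigr).
\end{equation}

\step{Step 2: selecting one edge of the first leg.} We claim that
\begin{equation}\label{eq:select}
 \cov(g,h)=\sum_{y,s}b_g(y,s)\,\one\{|ys|>|y|\}\,\one\{gy\in[y,g],\ gy\ne y\}\,\phi(y^{-1}gy,s).
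\end{equation}
Both sides vanish for $g=e$. Otherwise write $g=aua^{-1}$ without cancellation, where $u\ne e$ is cyclically reduced. The first two factors select the edges $(y,ys)$ of $[e,g]$ in their forward direction. The word $y^{-1}gy$ is cyclically reduced only if $y$ lies on the axis of $g$, and this axis meets $[e,g]$ in $[a,au]$. The element $g$ translates its axis by $|u|$. So, for $y\in[a,au]$, the condition $gy\in[y,g]$ holds exactly when $y=a$. For this $y$ we have $y^{-1}gy=u$, and $s$ is the first letter of $u$. Now \eqref{eq:phi} gives $\phi(u,s)=\cov(g,h)$, which proves \eqref{eq:select}.

\step{Step 3: expansion along the walk.} Let $y=X_i$. The vertex $gy$ lies on $[y,g]$ and differs from $y$ exactly when $[y,g]$ contains an edge $\{gy,gy\sigma\}$ such that $gy\sigma$ is farther from $g$ than $gy$ is. The latter condition means $|y\sigma|>|y|$. There is at most one such edge on $[y,g]$, and it is traversed towards $gy$. Counting the net crossings of the walk $X_i,\dots,X_n$, we get
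\[
 \one\{gy\in[y,g],\ gy\ne y\}=-\sum_{\sigma\in S}\one\{|y\sigma|>|y|\}\sum_{l=i}^n\eps_\sigma(i,l)\,\one\{X_l=gy\}.
\]
Substituting \eqref{eq:net} and then this identity into \eqref{eq:select} yields \eqref{eq:walk}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}

\begin{proof}
By \eqref{eq:norms} and homogeneity we may assume $\|\beta(x)\|=1$. Constants $C$ depend only on $x$ and $r$. Write every element of the support of $x$ as a block of exactly $m$ letters, for some $m\ge1$. Then $x^p$ is a weighted sum of words of $n=mp$ letters, each made of $p$ blocks.

We apply \eqref{eq:walk} to each word. Fix $s,\sigma,i,l,j$, and fix the at most six blocks that contain the letters numbered $i,i+1,l,l+1,j,j+1$. There are at most $Cp^3$ such choices. Each choice determines the factor $\eps_s(i)\eps_\sigma(i,l)\eps'_s(j)$, and the weights of the fixed blocks are bounded. The times $i,l,j$ divide the word into four intervals, some of which may be empty. After summation over the remaining blocks, each interval contributes an element of the form $\gamma x^t\gamma'$, which we call a \textit{piece}. The lengths of the four pieces add up to at most $n$. By \eqref{eq:norms} and Corollary \ref{cor:powers}, every piece $y$ satisfies
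\begin{equation}\label{eq:piece}
 \|y\|_2\le\|\lambda(y)\|\le\|\beta(y)\|\le1,\qquad\|\Pert(y)\|_{\HS}\le Cp^{16}.
\end{equation}
Let $y_1,\dots,y_4$ be the pieces in their order. It suffices to bound by $Cp^{18}$ the sum $\Sigma$ of $\prod_{a=1}^4y_a(g_a,h_a)$, weighted by the three indicator functions in the second line of \eqref{eq:walk}. Write $\chi=\chi_{s,\sigma}$.

\step{Case 1: $i\le j\le l$.} The weight is $\chi(g_1)$ and the constraints are
\[
 g_4g_1=e,\qquad g_2g_3=h_3h_4h_1h_2 .
\]
Put $y_1^\chi(g,h)=\chi(g)y_1(g,h)$, and let $D$ be the restriction of $y_4y_1^\chi$ to $\{e\}\times\F$. Then $\Sigma=\Xi(y_2,y_3D)$. The element $D$ has one leg, and $\|D\|_2\le\|\lambda(y_4)\|\|y_1^\chi\|_2\le1$. By \eqref{eq:haagerup} and the Cauchy--Schwarz inequality, $\|\beta(D)\|\le(n+1)^{3/2}$. Therefore $\|y_3D\|_2\le1$ and, by \eqref{eq:oneleg},
\[
 \|\Pert(y_3D)\|_{\HS}\le\|\Pert(y_3)\|_{\HS}\|\beta(D)\|+(n+1)^{15}\le Cp^{18}.
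\]
Lemma \ref{lem:crossing} and \eqref{eq:piece} give $|\Sigma|\le Cp^{18}$.

\step{Case 2: $j<i$.} The weight is $\chi(g_1g_2)$ and the constraints are
\[
 g_4g_1g_2=e,\qquad g_3=h_2h_3h_4h_1 .
\]
In particular the weight equals $\chi(g_4^{-1})$. Put $y_4^\chi(g,h)=\chi(g^{-1})y_4(g,h)$, $D'=y_4^\chi y_1$, $D''=y_2$ and $A=y_3$. The second constraint says that $\beta(g_3,h_3)$ maps $\delta_{(h_4h_1)^{-1}}$ to $\delta_{h_2}$. Hence
\begin{equation}\label{eq:case2}
 \Sigma=\sum_{g\in\F}\ \sum_{h',h''\in\F}D'(g,h')\,D''(g^{-1},h'')\,\langle\beta(A)\delta_{h'^{-1}},\delta_{h''}\rangle .
\end{equation}
Estimate the inner sum by the operator norm, and then apply the Cauchy--Schwarz inequality in $g$. This gives $|\Sigma|\le\|\beta(A)\|\|D'\|_2\|D''\|_2\le1$.

\step{Case 3: $j>l$.} The weight is $\chi(g_1)$ and the constraints are
\[
 g_3g_4g_1=e,\qquad g_2=h_4h_1h_2h_3 .
\]
Formula \eqref{eq:case2} holds with $D'=y_3$, $D''=y_4y_1^\chi$ and $A=y_2$, where $y_1^\chi$ is as in Case 1. Again $|\Sigma|\le1$.
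\end{proof}

\section{Strong convergence}\label{sec:strong}

\subsection{The main result and its consequences}

\begin{theorem}\label{thm:main}
Let $r\ge2$. Almost surely, $\|\pi_N(x)\|\to\|\beta(x)\|$ for all $x\in\C[G]$.
\end{theorem}

The proof is given in Subsection \ref{sec:proof}. We first add the Bell projection to the family.

\begin{corollary}\label{cor:bell_projection}
Almost surely, the norm of every noncommutative polynomial in $\pi_N(\gamma)$ $(\gamma\in G)$ and $q_N$ converges to the norm of the same polynomial in $\beta(\gamma)$ $(\gamma\in G)$ and $q$.
\end{corollary}

\begin{proof}
Fix $\vartheta$ with $\sqrt{2r-1}/r<\vartheta<1$. By \ref{H5}, almost surely $\|\pi_N(x_0^p)-q_N\|\le\vartheta^p$ for all large $N$ and all $p\ge1$. The representation $\beta(g,g)$ is tempered on $\delta_e^\perp$, and the simple random walk on $\F$ has spectral radius $\sqrt{2r-1}/r$. Hence $\|\beta(x_0^p)-q\|\le\vartheta^p$ as well. Replace the projections by $x_0^p$, apply Theorem \ref{thm:main}, and let $p\to\infty$.
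\end{proof}

By the theorem of Akemann and Ostrand \cite{AO}, see also \cite{BO}, the $C^*$-algebra generated by $\beta(G)$ contains the compact operators, and its quotient by them is $C^*_\lambda(G)$. For selfadjoint $x$, the essential spectrum of $\beta(x)$ is thus the spectrum of $\lambda(x)$. This is the limiting spectrum of the model with independent legs. The next result describes what happens outside of it.

\begin{corollary}\label{cor:outliers}
Let $x=x^*\in\C[G]$. Almost surely, the spectrum of $\pi_N(x)$ converges to the spectrum of $\beta(x)$ in the Hausdorff distance, and
\[
 \lim_{N\to\infty}\Tr f(\pi_N(x))=\Tr f(\beta(x))
\]
for every continuous $f$ that vanishes in a neighbourhood of the spectrum of $\lambda(x)$.
\end{corollary}

\begin{proof}
By polynomial approximation, $\|f(\pi_N(x))\|\to\|f(\beta(x))\|$ for all continuous $f$. This gives the first assertion. For the second, it remains to identify multiplicities. Let $E$ be the eigenprojection of $\beta(x)$ at a discrete eigenvalue, and let $d$ be its rank. Let $E_N$ be the spectral projection of $\pi_N(x)$ for a small interval around that eigenvalue. For large $N$, the projections $E$ and $E_N$ are the same continuous function of $\beta(x)$ and $\pi_N(x)$.

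The vector $\delta_e$ is cyclic. So we can choose $y_1,\dots,y_d\in\C[G]$ such that the Gram matrix of the vectors $\beta(y_a)\delta_e$ is within $1/4$ of the identity, and $\sum_a\beta(y_a)q\beta(y_a)^*$ is at distance less than $1/4$ from $E$. Put $Z_N=\sum_a\pi_N(y_a)q_N\pi_N(y_a)^*$. By Corollary \ref{cor:bell_projection}, $\|Z_N-E_N\|<1/4$ for large $N$. By \eqref{eq:vacuum}, $Z_N$ has $d$ eigenvalues larger than $1/2$ for large $N$, and its other eigenvalues vanish. Hence $E_N$ has rank $d$.
\end{proof}

\begin{remark}
The proof shows that the outlier eigenvectors are approximated by vectors $\pi_N(y)\Omega_N$, that is, by fixed polynomials in the $U_i$ and their adjoints. Write $\varphi=\langle\,\cdot\,\delta_e,\delta_e\rangle$. On the ideal generated by $q$, the nonnormalized trace obeys
\[
 \Tr(a_0qa_1\cdots qa_n)=\varphi(a_na_0)\varphi(a_1)\cdots\varphi(a_{n-1}).
\]
Up to the order of $a_0$ and $a_n$, this is the cyclic-antimonotone rule of \cite{FH}. The limit of \eqref{eq:model} thus has the structure of type B${}^\prime$, with the Bell projection as the generator of the perturbations.
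\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We follow the polynomial method \cite{CGTV}. We apply it to the difference of the two models, so that \ref{H3} and \ref{H4} dispose of all terms except the covariance. A similar use of concentration appears in \cite{CGV}.

Fix a selfadjoint $x\ne0$ and an integer $m\ge\max(1,\len x)$. Put $K=\|x\|_1$ and $\|f\|=\sup_{[-K,K]}|f|$, and define
\[
 \Delta_N(f)=\E\Tr f(\pi_N(x))-\E\Tr f(\pi_N'(x)).
\]

\begin{lemma}\label{lem:polynomial}
There is a constant $C$ such that, for every real polynomial $f$ of degree at most $d$ $(d\ge1)$ and every $N$,
\[
 |\cov(f(x))|\le Cd^{16}\|f\|,\qquad|\Delta_N(f)-\cov(f(x))|\le\frac{Cd^{24}}{N}\|f\| .
\]
\end{lemma}

\begin{proof}
Put $L=md$, $D=2L^2+L+2$, $\delta=1/(2D^2)$ and $w(t)=\prod_{j=1}^L(1-j^2t^2)^L$. The number $\Delta_N(f)$ is the value of the linear extension of $\cov_N$ at $f(x)$. By \ref{H2}, there is a Laurent polynomial $P$ with powers at most $D$ such that
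\[
 P(1/N)=N^{-2}\,w(1/N)\,\Delta_N(f),\qquad N\ge L.
\]
By \ref{H1}, $P$ is a polynomial and $P(t)=\cov(f(x))\,t^2+O(t^3)$. Since $|\Delta_N(f)|\le2N^2\|f\|$, we have $|P(1/N)|\le2\|f\|$ for $N\ge L$.

Let $M$ be the maximum of $|P|$ on $[0,\delta]$. Markov's inequality gives $|P^{(j)}|\le\delta^{-2j}M$ on this interval. Every point of $[0,\delta]$ is within $\delta^2/2$ of some $1/N$ with $N\ge1/\delta$. Hence $M\le2\|f\|+M/2$, that is, $M\le4\|f\|$. It follows that $|\cov(f(x))|\le2\delta^{-4}\|f\|$. For $N\ge1/\delta$, Taylor's formula gives
\[
 |w(1/N)\Delta_N(f)-\cov(f(x))|\le\delta^{-6}\|f\|/N .
\]
For these $N$ we also have $0\le1-w(1/N)\le L^4/N^2\le1/(2N)$. Therefore
\[
 |\Delta_N(f)-\cov(f(x))|\le4\delta^{-6}\|f\|/N .
\]
For $N<1/\delta$ the same bound follows from $|\Delta_N(f)|\le2\delta^{-2}\|f\|$ and the bound on $\cov(f(x))$. Finally, $\delta^{-1}\le Cd^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
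By the $C^*$-identity it suffices to treat selfadjoint elements. All norms are dominated by $\|\cdot\|_1$, so a countable dense set of such elements is enough. We keep $x$ fixed as above and put $\rho=\|\beta(x)\|$.

\step{Step 1: lower bound.} By \eqref{eq:vacuum}, almost surely $\|\pi_N(y)\Omega_N\|\to\|\beta(y)\delta_e\|$ for every $y\in\C[G]$. Apply this to $y$ and to $xy$. Since $\delta_e$ is cyclic, we obtain $\liminf\|\pi_N(x)\|\ge\rho$.

\step{Step 2: the limiting distribution of the difference.} Expand a smooth function $f$ in Chebyshev polynomials on $[-K,K]$. Its $d$-th coefficient is at most $C_jd^{-j}\|f\|_{C^j}$ for every $j$. By Lemma \ref{lem:polynomial}, the functional $f\mapsto\cov(f(x))$ therefore extends to a distribution $\nu$ supported in $[-K,K]$, and
\begin{equation}\label{eq:Delta}
 \Delta_N(f)=\nu(f)+O(1/N)\qquad\text{for every smooth }f.
\end{equation}
The moments of $\nu$ are $\cov(x^p)$. By Theorem \ref{thm:growth}, its Cauchy transform $\sum_p\cov(x^p)z^{-p-1}$ extends analytically to $|z|>\rho$. A compactly supported distribution is the jump of its Cauchy transform across the real axis. Hence $\nu$ is supported in $[-\rho,\rho]$.

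\step{Step 3: upper bound.} Let $\eps>0$. Choose a smooth $f$ with $0\le f\le1$ such that $f(t)=0$ for $|t|\le\rho+\eps$ and $f(t)=1$ for $|t|\ge\rho+2\eps$. Then $\nu(f)=0$, and \eqref{eq:Delta} gives
\[
 \PP(\|\pi_N(x)\|\ge\rho+2\eps)\le\E\Tr f(\pi_N(x))\le N^2\,\PP(\|\pi_N'(x)\|>\rho+\eps)+O(1/N).
\]
Since $\|\lambda(x)\|\le\rho$, the last probability is exponentially small by \ref{H3} and \ref{H4}. Thus $\|\pi_N(x)\|\to\rho$ in probability. By \ref{H3} the convergence is almost sure.
\end{proof}

\section{Minimum output entropy of conjugate channels}\label{sec:channels}

Consider the quantum channel
\[
 \Phi_N\colon\M_N(\C)\to\M_r(\C),\qquad\Phi_N(\varrho)=\frac1r\bigl[\Tr(U_i\varrho\,U_{i'}^*)\bigr]_{i,i'=1}^r ,
\]
and let $\overline\Phi_N$ be defined in the same way from the $\overline{U_i}$. The channel $\Phi_N$ is complementary to $\varrho\mapsto\frac1r\sum_iU_i\varrho\,U_i^*$. On pure inputs, complementary channels and their tensor products have the same output entropies. This is the equal weight version of the example of Hastings \cite{Has2}. It was analysed through Haagerup's inequality by Collins \cite{Col} and by Collins and Youn \cite{CY}. We write $H(\varrho)=-\Tr\varrho\log\varrho$, with the natural logarithm, and $H_{\min}$ for the minimum of the output entropy over all input states.

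\subsection{The limiting variational problem}

For a unit vector $\xi\in\ell^2(\F)$, let $\Gamma(\xi)$ be the $r^2\times r^2$ Gram matrix
\[
 \Gamma(\xi)_{(i,j),(i',j')}=\langle\beta(s_i,s_j)\xi,\beta(s_{i'},s_{j'})\xi\rangle .
\]

\begin{theorem}\label{thm:limit}
Let $r\ge2$. Almost surely, the set
\[
 \mathcal C_N=\bigl\{\bigl((\Phi_N\otimes\overline\Phi_N)(\varrho),\ \Tr\varrho q_N\bigr):\varrho\text{ is a state on }\C^N\otimes\C^N\bigr\}
\]
converges in the Hausdorff distance to the closed convex hull $\mathcal C$ of the points $(r^{-2}\Gamma(\xi),|\xi(e)|^2)$, $\|\xi\|=1$. In particular,
\[
 \lim_{N\to\infty}H_{\min}(\Phi_N\otimes\overline\Phi_N)=\inf_{\|\xi\|=1}H(r^{-2}\Gamma(\xi)).
\]
\end{theorem}

\begin{proof}
As in \cite{CFN3}, we compare support functions. For a Hermitian $r^2\times r^2$ matrix $A$ put
\[
 x_A=r^{-2}\sum_{i,j,i',j'}A_{(i',j'),(i,j)}\,(s_{i'}^{-1}s_i,\ s_{j'}^{-1}s_j)\in\C[G].
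\]
At the point $(A,b)$, where $b\in\mathbb R$, the support function of $\mathcal C_N$ is the top of the spectrum of $\pi_N(x_A)+bq_N$. That of $\mathcal C$ is the top of the spectrum of $\beta(x_A)+bq$. After adding a large constant these are norms, so they converge by Corollary \ref{cor:bell_projection}. For uniformly bounded compact convex sets in finite dimension, this implies Hausdorff convergence. The last assertion follows because $H$ is continuous and concave.
\end{proof}

\subsection{Optimality of the Bell state}

The matrix $\Gamma(\delta_e)$ has the eigenvalue $r$ once, the eigenvalue $1$ with multiplicity $r^2-r$, and no other nonzero eigenvalue. By \eqref{eq:vacuum}, the output entropy of the Bell state therefore converges to
\[
 H_{\rm Bell}=2\log r-\frac{\log r}{r}.
\]

\begin{theorem}\label{thm:bell}
Let $r\ge10^{14}$. Almost surely, $H_{\min}(\Phi_N\otimes\overline\Phi_N)\to H_{\rm Bell}$. More precisely,
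\[
 H\bigl((\Phi_N\otimes\overline\Phi_N)(\varrho)\bigr)\ge H_{\rm Bell}+\frac{1-\Tr\varrho q_N}{r}-o(1)
\]
uniformly over all states $\varrho$. Consequently, every sequence of asymptotic minimizers has fidelity tending to $1$ with the Bell state.
\end{theorem}

\begin{proof}
The function $(\varrho',t)\mapsto H(\varrho')-(1-t)/r$ is continuous and concave. By Theorem \ref{thm:limit} it suffices to bound it on the points that generate $\mathcal C$. Let $\xi=\alpha\delta_e+\zeta$ be a unit vector with $\zeta\perp\delta_e$. Put $\eps=\|\zeta\|^2=1-|\alpha|^2$ and $\Gamma=\Gamma(\xi)$. Since $H(r^{-2}\Gamma)=2\log r-r^{-2}\Tr\Gamma\log\Gamma$, our goal is
\begin{equation}\label{eq:goal}
 \Tr\Gamma\log\Gamma\le r\log r-r\eps .
\end{equation}

\step{Step 1: reduction to a quadratic quantity.} Let $\psi=r^{-1/2}\sum_ie_i\otimes e_i$ and $a=\langle\Gamma\psi,\psi\rangle=\frac1r\|\sum_i\beta(s_i,s_i)\xi\|^2$. The operators $\beta(g,g)$ fix $\delta_e$ and form a tempered representation on $\delta_e^\perp$. So \eqref{eq:haagerup} gives
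\begin{equation}\label{eq:a}
 r(1-\eps)\le a\le r(1-\eps)+4\eps\le r .
\end{equation}
Let $\Lambda$ act as $r$ on $\psi$ and as the identity on $\psi^\perp$. Expanding in eigenbases of $\Gamma$ and $\Lambda$ and using $\log t\le t-1$, we get
\begin{align}
 \Tr\Gamma\log\Gamma&\le\Tr\Gamma\log\Lambda+\Tr\Gamma^2\Lambda^{-1}-\Tr\Gamma\notag\\
 &\le a\log r+\|\Gamma\|_{\HS}^2-\frac{r-1}{r}a^2-r^2. \label{eq:quadratic}
\end{align}
Put $W=\{s_{i'}^{-1}s_i: i\ne i'\}$ and $\varphi(u,v)=\langle\beta(u,v)\xi,\xi\rangle$. Then $|W|=r^2-r$, and
\begin{equation}\label{eq:HS}
 \|\Gamma\|_{\HS}^2-r^2=r\sum_{u\in W}\bigl(|\varphi(u,e)|^2+|\varphi(e,u)|^2\bigr)+\sum_{u\in W}|\varphi(u,u)|^2+\sum_{\substack{u,v\in W\\u\ne v}}|\varphi(u,v)|^2 .
\end{equation}

\step{Step 2: the first two sums.} By \eqref{eq:haagerup} and duality, the coefficients $\langle\varrho(u)\zeta,\zeta\rangle$ of a tempered representation have norm at most $3\eps$ in $\ell^2(W)$. We have
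\[
 \varphi(u,e)=\alpha\overline{\zeta(u)}+\overline\alpha\,\zeta(u^{-1})+\langle\beta(u,e)\zeta,\zeta\rangle .
\]
Its norm in $\ell^2(W)$ is at most $2|\alpha|\sqrt\eps+3\eps\le\sqrt{13\eps}$. The same holds for $\varphi(e,u)$. So the first term of \eqref{eq:HS} is at most $26r\eps$.

The mean of $\varphi(u,u)$ over $W$ is $(a-1)/(r-1)$, and $\varphi(u,u)=|\alpha|^2+\langle\beta(u,u)\zeta,\zeta\rangle$. The sum of squared deviations from the mean is at most the sum of squared deviations from $|\alpha|^2$, which is at most $9\eps^2$. Using \eqref{eq:a}, we obtain
\[
 \sum_{u\in W}|\varphi(u,u)|^2-\frac{r-1}ra^2\le\frac{(r-a)\bigl(r-(2r-1)a\bigr)}{r(r-1)}+9\eps^2\le\frac{r-a}{r-1}+9\eps\le11\eps .
\]

\step{Step 3: the third sum.} Let $u=s_{i'}^{-1}s_i$ and $v=s_{j'}^{-1}s_j$ be distinct elements of $W$. We split $\beta(u,v)$ into its main part and its perturbation part.

If $o((u,v),k)=1$, then $[e,u^{-1}]$ and $[k,kv^{-1}]$ traverse a common edge in the same direction. Comparing the signs of the letters, this is the first edge of both paths or the second edge of both. Hence
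\[
 \langle\Pert(u,v)\xi,\xi\rangle=\one\{i=j\}\,\alpha\,\overline{\zeta(s_{i'}^{-1}s_{j'})}+\one\{i'=j'\}\,\overline\alpha\,\zeta(s_i^{-1}s_j).
\]
At most one indicator is nonzero, so the squares of these numbers add up to at most $2r\eps$.

For the main part, $\langle\Main(u,v)\delta_e,\delta_e\rangle=0$, and therefore
\[
 \langle\Main(u,v)\xi,\xi\rangle=\langle\Main(u,v)\zeta,\xi\rangle+\alpha\langle\Main(u,v)\delta_e,\zeta\rangle .
\]
By Lemma \ref{lem:main_part} for words of length $2$ and duality, each of the two terms has norm at most $225\sqrt\eps$ in $\ell^2(W\times W)$. Thus the third sum is at most $(\sqrt{2r}+450)^2\eps\le3r\eps$.

\step{Step 4: conclusion.} Inserting these bounds and \eqref{eq:a} into \eqref{eq:quadratic} gives
\[
 \Tr\Gamma\log\Gamma\le r\log r-\eps\bigl((r-4)\log r-29r-11\bigr).
\]
For $r\ge10^{14}$ we have $\log r>32$, so the bracket exceeds $r$. This proves \eqref{eq:goal}.
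\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} C.~A. Akemann and P.~A. Ostrand, On a tensor product $C^*$-algebra associated with the free group on two generators, J. Math. Soc. Japan 27 (1975).

\bibitem{BeC} S.~T. Belinschi and M. Capitaine, Strong convergence of tensor products of independent G.U.E. matrices, arXiv:2205.07695.

\bibitem{BCN} S.~T. Belinschi, B. Collins and I. Nechita, Almost one bit violation for the additivity of the minimum output entropy, Comm. Math. Phys. 341 (2016).

\bibitem{BC1} C. Bordenave and B. Collins, Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations, Invent. Math. 237 (2024).

\bibitem{BC2} C. Bordenave and B. Collins, Norm of matrix-valued polynomials in random unitaries and permutations, arXiv:2304.05714.

\bibitem{BO} N.~P. Brown and N. Ozawa, $C^*$-Algebras and Finite-Dimensional Approximations, Amer. Math. Soc., 2008.

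\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J.~A. Tropp and R. van Handel, A new approach to strong convergence, arXiv:2405.16026.

\bibitem{CGV} C.-F. Chen, J. Garza-Vargas and R. van Handel, A new approach to strong convergence II. The classical ensembles, arXiv:2412.00593.

\bibitem{Col} B. Collins, Haagerup's inequality and additivity violation of minimum output entropy, Houston J. Math. 44 (2018).

\bibitem{CFN1} B. Collins, M. Fukuda and I. Nechita, Towards a state minimizing the output entropy of a tensor product of random quantum channels, J. Math. Phys. 53 (2012).

\bibitem{CFN2} B. Collins, M. Fukuda and I. Nechita, Low entropy output states for products of random unitary channels, Random Matrices Theory Appl. 2 (2013).

\bibitem{CFN3} B. Collins, M. Fukuda and I. Nechita, On the convergence of output sets of quantum channels, J. Operator Theory 73 (2015).

\bibitem{CHS} B. Collins, T. Hasebe and N. Sakuma, Free probability for purely discrete eigenvalues of random matrices, J. Math. Soc. Japan 70 (2018).

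\bibitem{CM} B. Collins and C. Male, The strong asymptotic freeness of Haar and deterministic matrices, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{CN} B. Collins and I. Nechita, Random quantum channels I: graphical calculus and the Bell state phenomenon, Comm. Math. Phys. 297 (2010).

\bibitem{CS} B. Collins and P. \'Sniady, Integration with respect to the Haar measure on unitary, orthogonal and symplectic group, Comm. Math. Phys. 264 (2006).

\bibitem{CY} B. Collins and S.-G. Youn, Additivity violation of the regularized minimum output entropy, Doc. Math. 27 (2022).

\bibitem{Fin} H. Finner, A generalization of H\"older's inequality and some probability inequalities, Ann. Probab. 20 (1992).

\bibitem{FH} K. Fujie and T. Hasebe, Free probability of type B prime, arXiv preprint, 2023.

\bibitem{FN} M. Fukuda and I. Nechita, Asymptotically well-behaved input states do not violate additivity for conjugate pairs of random quantum channels, Comm. Math. Phys. 328 (2014).

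\bibitem{Haa} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, Invent. Math. 50 (1979).

\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group, Ann. of Math. 162 (2005).

\bibitem{Has1} M.~B. Hastings, Random unitaries give quantum expanders, Phys. Rev. A 76 (2007).

\bibitem{Has2} M.~B. Hastings, Superadditivity of communication capacity using entangled inputs, Nature Physics 5 (2009).

\bibitem{HW} P. Hayden and A. Winter, Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$, Comm. Math. Phys. 284 (2008).

\bibitem{Hay} B. Hayes, A random matrix approach to the Peterson--Thom conjecture, Indiana Univ. Math. J. 71 (2022).

\bibitem{MdlS} M. Magee and M. de la Salle, Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations, arXiv:2409.03626.

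\bibitem{MM} E. Meckes and M. Meckes, Spectral measures of powers of random matrices, Electron. Commun. Probab. 18 (2013).

\bibitem{MSS} J.~A. Mingo, P. \'Sniady and R. Speicher, Second order freeness and fluctuations of random matrices II. Unitary random matrices, Adv. Math. 209 (2007).

\bibitem{Pis} G. Pisier, Quantum expanders and geometry of operator spaces, J. Eur. Math. Soc. 16 (2014).

\bibitem{Rad} F. R\u{a}dulescu, Combinatorial aspects of Connes's embedding conjecture and asymptotic distribution of traces of products of unitaries, in: Operator Theory 20, Theta, Bucharest, 2006.

\bibitem{Shl} D. Shlyakhtenko, Free probability of type-B and asymptotics of finite-rank perturbations of random matrices, Indiana Univ. Math. J. 67 (2018).

\bibitem{Voi} D. Voiculescu, Free probability for pairs of faces I, Comm. Math. Phys. 332 (2014).

\end{thebibliography}

\end{document}
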